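\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{cite}
\usepackage{indentfirst}
\usepackage{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\bCP}{\overline{\mathbb{CP}}{}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Emb}{\mathrm{Emb}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Or}{\mathrm{O}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}

\numberwithin{equation}{section}

\title{Splittings of smooth mapping class groups and the stable filling-in problem for complex surfaces}
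\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $X$ be a simply connected smooth four-manifold whose intersection form is unimodular and contains a hyperbolic plane. We prove that the full automorphism group of the intersection form of $X\#2(S^2\times S^2)$ lifts homomorphically to its smooth mapping class group. In the closed case, the smooth mapping class group is therefore a split extension of the topological one. We also prove that on any closed simply connected four-manifold, every homologically trivial product of Dehn--Seidel twists becomes smoothly trivial after two stabilizations. In both results the number two is optimal. For complete intersection surfaces, the spin number is the only possible obstruction after one stabilization. If some defining equation has degree at least $15$, then every degeneration with a topological filling has a smooth filling after one stabilization.
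\end{abstract}

\section{Introduction}

In \cite{KLMM}, Konno, Lin, Mukherjee and Mu\~noz-Ech\'aniz asked when a product of Dehn twists along $(-2)$-spheres is smoothly isotopic to the identity. They showed that acting trivially on homology is not enough, by means of a further obstruction called the spin number. You and Zhang \cite{YZ} computed this number for Brieskorn--Pham monodromies. They obtained exotic diffeomorphisms of surfaces of general type, and degenerations that can be filled topologically but not smoothly. In these examples, a relation among isometries of the intersection form fails to hold among the diffeomorphisms that induce them. We show that two stabilizations repair all such relations at once.

Unless stated otherwise, $X$ is a smooth, compact, oriented, simply connected $4$-manifold whose boundary is empty or an integral homology sphere. We write $L_X$ for the unimodular lattice $H_2(X;\Z)$, and
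\[
\Mod(X):=\pi_0\mathrm{Diff}^+(X,\partial X),\qquad X_k:=X\#k(S^2\times S^2).
\]
Wall \cite{Wall} proved that $\Mod(X_1)\to\Or(L_{X_1})$ is surjective when $L_X$ is indefinite. Our main result says that, with one more summand, the diffeomorphisms can be chosen compatibly with composition.

\begin{thm}\label{thm:split}
Suppose that $L_X$ contains a hyperbolic plane. Then there is a homomorphism
\[
s:\Or(L_{X_2})\longrightarrow\Mod(X_2)
\]
such that $s(g)$ acts on homology as $g$, for every $g$. It sends the reflection in each non-characteristic class of square $-2$ to the Dehn twist along a sphere in that class.
\end{thm}

For closed $X$, the group $\Or(L_{X_2})$ is the topological mapping class group of $X_2$ \cite{Freedman,Quinn,GGHKP}. So $\pi_0\mathrm{Diff}^+(X_2)\to\pi_0\mathrm{Homeo}^+(X_2)$ is a split surjection. The hypothesis holds for every indefinite form other than $\langle1\rangle\oplus\langle-1\rangle$. For example, the theorem covers $m\CP^2\#n\bCP^2$ for $m,n\ge3$ and $m+n\ge7$, the manifolds $n(S^2\times S^2)$ for $n\ge3$, and $mK3\#n(S^2\times S^2)$ for $m\ge1$ and $n\ge2$.

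Splittings over the image of the mapping class group were known for the $K3$ surface \cite{BK}, and for $n\CP^2$ and the two $S^2$-bundles over $S^2$ \cite{Baraglia}. Baraglia \cite{Baraglia} also proved that there is no splitting for $2\CP^2\#n\bCP^2$ with $n\ge11$. This manifold is a single stabilization of an indefinite manifold, and a double stabilization of a definite one. Hence in Theorem \ref{thm:split} one can neither replace $X_2$ by $X_1$ nor drop the hypothesis on $L_X$.

\begin{rmk}
By Theorem \ref{thm:split}, every homomorphism from the fundamental group of a surface to $\Or(L_{X_2})$ is the monodromy of a smooth $X_2$-bundle. Likewise, any non-characteristic classes of square $-2$ whose reflections multiply to the identity are the vanishing classes of a smooth Lefschetz fibration over $S^2$ with fiber $X_2$, in the sense of \cite{KLMM}.
\end{rmk}

Extension by the identity defines the stabilization map $\st:\Mod(X)\to\Mod(X_1)$. A homologically trivial diffeomorphism of a closed $X$ is killed by some number of stabilizations \cite{Kreck,Quinn,GGHKP}, but the proof gives no bound. One stabilization suffices for Ruberman's examples \cite{AKMR}, and does not suffice for the neck twist of $K3\#K3$ \cite{Lin}. We obtain a uniform answer to the stable form of the question in \cite{KLMM}.

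\begin{thm}\label{thm:two}
Let $\varphi\in\Mod(X)$ be a product of Dehn twists along embedded spheres of square $\pm2$. If $\varphi$ acts trivially on $L_X$, then $\st^2(\varphi)=1$ in $\Mod(X_2)$.
\end{thm}

Nothing is assumed about the intersection form, the number of spheres, or their position. The bound is optimal (Remark \ref{rmk:sharp}). The statement is false for arbitrary diffeomorphisms, since Kang, Park and Taniguchi \cite{KPT} found one on a contractible manifold that survives two stabilizations.\\

We apply these methods to the smooth version, studied in \cite{YZ}, of Friedman's filling-in problem \cite{Friedman}.

\begin{defn}
Let $\mathcal X^*$ be a smooth $X$-bundle over the punctured disc, with monodromy $\psi$. Its $k$-fold stabilization is the $X_k$-bundle with monodromy $\st^k(\psi)$. A smooth (respectively topological) filling of a bundle is an extension to a smooth (respectively topological) fiber bundle over the whole disc.
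\end{defn}

\begin{thm}\label{thm:fill}
Let $\mathcal X^*$ be a family of smooth complete intersection surfaces in $\CP^n$ with $p_g>0$, parametrized by the punctured disc. Suppose that $\mathcal X^*$ has a topological filling. Then its two-fold stabilization has a smooth filling. Its one-fold stabilization has a smooth filling in each of the following cases:
\begin{itemize}
\item the monodromy is a product of twists along vanishing spheres with even spin number, which always holds after a base change of order two;
\item one of the defining equations has degree at least $15$.
\end{itemize}
\end{thm}

No condition is placed on the central fiber, which may have arbitrary singularities. The families of \cite{YZ} belong to the second case and have no smooth filling, so the stabilization cannot be omitted. We do not decide whether those families acquire a smooth filling after an even base change without stabilization.\\

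The proofs use no gauge theory. We study the diffeomorphisms that Wall constructed by pushing a circle around a loop. By a theorem of Kosanovi\'c \cite{Kosanovic}, they depend only on homological data. We show that they satisfy the Steinberg relations of the orthogonal group, and that stabilized Dehn twists are explicit words in them and in the twists of the new summand. An algebraic argument then reduces all remaining relations to Milnor's computation of $K_2(\Z)$ \cite{Milnor}. The generator of $K_2(\Z)$ is what the spin number detects.

Section \ref{sec:pre} recalls Eichler transformations, Dehn twists and the spin number. Section \ref{sec:wall} treats Wall's diffeomorphisms. Section \ref{sec:alg} contains the algebraic argument, and Section \ref{sec:crit} gives a criterion for applying it. Theorems \ref{thm:split} and \ref{thm:two} are proved in Section \ref{sec:two}, and Theorem \ref{thm:fill} in Section \ref{sec:fill}.

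\section{Preliminary}\label{sec:pre}

We write $q(v)=\frac12v\cdot v$, and $L_X^{\ev}\subset L_X$ for the sublattice of classes of even square. A hyperbolic plane $U_i$ comes with a basis $e_i,f_i$ of isotropic vectors satisfying $e_i\cdot f_i=1$. Orthogonal sums of such planes are abbreviated as $U_{12}$, $U_{123}$, and so on.

\begin{defn}
Let $u\cdot u=u\cdot v=0$. The Eichler transformation $E(u,v)$ is the isometry
\[
E(u,v)x=x+(x\cdot u)v-(x\cdot v)u-q(v)(x\cdot u)u.
\]
\end{defn}

It is additive in $v$, and $E(u,u)=1$. Moreover $gE(u,v)g^{-1}=E(gu,gv)$ for any isometry $g$, and $E(u,u')=E(u',-u)$ if $u'$ is also isotropic.

\begin{prop}[{\cite[Section 3]{GHS}}]\label{prop:eichler}
Let $\Lambda=U_{12}\oplus N$ be a nondegenerate even lattice. Let $E(\Lambda)$ be the group generated by $E(e_1,v)$ and $E(f_1,v)$ for $v\in\Lambda\cap U_1^\perp$.
\begin{enumerate}
\item The transformations $E(u,u')$ with $u\in\{e_1,f_1\}$ and $u'\in\{e_2,f_2\}$ generate a group that moves any vector of $U_{12}$ into $U_2$.
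\item $E(\Lambda)$ is transitive on the vectors $x\in\Lambda$ of a given square with $x\cdot\Lambda=\Z$.
\item If $N$ contains a hyperbolic plane, then $E(\Lambda)$ consists of all isometries that act trivially on $\Lambda^*/\Lambda$ and preserve the orientations of the maximal positive and of the maximal negative subspaces.
\end{enumerate}
\end{prop}

The first statement is the Smith normal form for $2\times2$ matrices, the second is Eichler's criterion, and the third rests on a theorem of Kneser.\\

\textbf{We turn to diffeomorphisms.} Every class in $\Mod(X)$ has a representative that is the identity on a ball. Up to isotopy fixing the ball, the only ambiguity is the Dehn twist along its boundary sphere. That twist is trivial after a connected sum with $S^2\times S^2$ or $\pm\CP^2$, because the rotation defining it extends over the new summand. In particular $\st$ is a well-defined homomorphism.

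An embedded sphere $A$ of square $-2$ has a Dehn--Seidel twist $\tau_A$ \cite{Seidel,KLMM}. For square $+2$, the twist is defined by reversing the ambient orientation. In both cases $\tau_A$ is independent of the orientation of $A$, and acts as the reflection $s_\alpha$ in $\alpha=[A]$. In the smooth mapping class group,
\begin{equation}\label{equ:twist}
\tau_A^2=1,\qquad g\tau_Ag^{-1}=\tau_{g(A)},\qquad(\tau_A\tau_B)^3=1,
\end{equation}
where in the last relation $A$ and $B$ have the same square and meet transversally in one point.\\

\textbf{Finally we describe the spin number through a double cover.} Assume $b^+(X)\ge2$, so that $m=b^+(X_1)\ge3$. Let $\mathcal E$ be a component of the space of linear embeddings $\R^m\to L_{X_1}\otimes\R$ with positive definite image. Since $\mathcal E\simeq\SO(m)$, its universal cover has two sheets. Let $\widetilde\Or$ be the group of lifts to this cover of the isometries preserving $\mathcal E$.

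If $\alpha\cdot\alpha<0$, the embeddings orthogonal to $\alpha$ form a deformation retract of $\mathcal E$, which $s_\alpha$ fixes pointwise. So $s_\alpha$ has a unique lift $\tilde s_\alpha$ that fixes the preimage of this subspace pointwise. It is an involution, depends continuously on $\alpha$, and satisfies $\tilde g\tilde s_\alpha\tilde g^{-1}=\tilde s_{g\alpha}$.

Suppose that a product $\tau_{A_1}\cdots\tau_{A_n}$ of twists along $(-2)$-spheres in $X$ acts trivially on $L_X$. Then $\tilde s_{[A_1]}\cdots\tilde s_{[A_n]}$ is a deck transformation, that is, an element $\Delta\in\Z/2$. Lifting the paths in the definition of \cite{KLMM} shows that $\Delta$ is their \textbf{spin number} modulo $2$.

\section{Wall's diffeomorphisms}\label{sec:wall}

Let $S\subset X$ be an oriented sphere of square zero with simply connected complement, and let $u=[S]$. Write $Y$ for the complement of an open tubular neighborhood of $S$. Surgery on $S$ produces $X_S=Y\cup(S^1\times D^3)$, which is simply connected and has $L_{X_S}=u^\perp/\Z u$.

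\begin{defn}
The group $T_S\subset\Mod(X)$ is the image of the kernel of $\Mod(Y)\to\Mod(X_S)$. Both maps are extension by the identity.
\end{defn}

The following combines Wall's construction \cite{Wall} with a result of Kosanovi\'c. The relevance of one to the other was pointed out by Ruberman; see \cite[Section 2.1]{Kosanovic}.

\begin{prop}\label{prop:wall}
The action on $L_X$ maps $T_S$ isomorphically onto the group of all $E(u,v)$ with $v\in L_X^{\ev}\cap u^\perp$. Denote by $t_S(v)$ the element acting as $E(u,v)$. Then:
\begin{enumerate}
\item $g\,t_S(v)g^{-1}=t_{g(S)}(gv)$ for every orientation-preserving diffeomorphism $g$ fixing $\partial X$;
\item $\st(t_S(v))$ is the element $t_S(v)$ of $\Mod(X_1)$;
\item if $S,S'$ are factor spheres of two disjoint $S^2\times S^2$ summands of $X$, with classes $u,u'$, then $t_S(u')=t_{S'}(-u)$.
\end{enumerate}
\end{prop}

\begin{proof}
By isotopy extension, the kernel of $\Mod(Y)\to\Mod(X_S)$ is the image of $\pi_1\Emb(S^1\times D^3,X_S)$. Restriction to the core circle gives an exact sequence
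\[
\Z/2\longrightarrow\pi_1\Emb(S^1\times D^3,X_S)\longrightarrow\pi_1\Emb(S^1,X_S),
\]
where $\Z/2$ is generated by a full rotation of $D^3$. This loop gives the twist along $S^1\times S^2=\partial(S^1\times D^3)$ that rotates $S^2$. The rotation extends over $D^2\times S^2$, so the twist is trivial in $\Mod(X)$.

For any simply connected $4$-manifold $M$, with or without boundary, taking the swept-out class is an isomorphism $\pi_1\Emb(S^1,M)\cong H_2(M)$ \cite[Corollary 2.1]{Kosanovic}. Wall \cite{Wall} showed that a loop of class $v$ lifts to framed circles exactly when $v\cdot v$ is even. He also showed that the resulting diffeomorphism acts as $E(u,v)$, up to a universal sign on $v$. This proves the first assertion.

For (1) and (2), the left side lies in the appropriate group $T$ by definition, and it has the same action on homology as the right side.

For (3), the complement of $S'$ in $X_S$ is simply connected and contains a parallel copy of $S'$. Choose the loop defining $t_S(u')$ in this complement. The resulting diffeomorphism is the identity near $S'$. After surgery on $S'$ the loop sweeps out the zero class, so the diffeomorphism is trivial in $\Mod(X_{S'})$. Hence $t_S(u')\in T_{S'}$, and it acts as $E(u,u')=E(u',-u)$.
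\end{proof}

\textbf{We now fix notation on $X_1$.} Let $e,f$ be the classes of the two factors of the new summand, and let $S$ be a factor sphere in class $e$. Let $\sigma$ and $\sigma_+$ be the twists along the antidiagonal and the diagonal, which are disjoint spheres in the classes $e-f$ and $e+f$. For $v\in L_X^{\ev}$, put
\[
t_e(v)=t_S(v),\qquad t_f(v)=\sigma t_e(v)\sigma .
\]
They act as $E(e,v)$ and $E(f,v)$. By Proposition \ref{prop:wall}(1), every $g\in\st(\Mod(X))$ satisfies
\begin{equation}\label{equ:equiv}
g\sigma=\sigma g,\qquad g\,t_e(v)g^{-1}=t_e(gv),\qquad g\,t_f(v)g^{-1}=t_f(gv).
\end{equation}

\begin{lem}\label{lem:word}
Let $A\subset X$ be a sphere in a class $\alpha$ of square $\pm2$, and let $r=\st(\tau_A)$. If $\alpha\cdot\alpha=-2$, then
\begin{equation}\label{equ:word}
\sigma r=t_f(\alpha)\,t_e(-\alpha)\,t_f(\alpha).
\end{equation}
If $\alpha\cdot\alpha=2$, then $r$ is a fixed word in $\sigma_+$ and $t_e(\alpha)$. In both cases $r$ depends only on $\pm\alpha$.
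\end{lem}

\begin{proof}
Tube $A$ to a parallel copy of $S$. This gives a sphere $A'$ in class $\alpha+e$, disjoint from $S$, that meets the diagonal and the antidiagonal once each. After surgery on $S$ the parallel copy bounds a $3$-ball, and $A'$ becomes isotopic to $A$. Therefore $t:=\tau_{A'}r$ lies in $T_S$. Evaluating on $f$ gives $t=t_e(\alpha)$ if $\alpha\cdot\alpha=-2$, and $t=t_e(-\alpha)$ if $\alpha\cdot\alpha=2$.

Suppose $\alpha\cdot\alpha=-2$. By \eqref{equ:equiv}, $r$ commutes with $\sigma$ and $rtr=t^{-1}$. The last relation in \eqref{equ:twist} then reads
\[
1=(\sigma\tau_{A'})^3=(\sigma tr)^3=\sigma t\sigma t^{-1}\sigma t\,r=t_f(\alpha)t_e(-\alpha)t_f(\alpha)\,\sigma r .
\]
Since $(\sigma r)^2=1$, this is \eqref{equ:word}. For $\alpha\cdot\alpha=2$, the same computation gives $r=\sigma_+t\sigma_+t^{-1}\sigma_+t$.
\end{proof}

For non-characteristic spheres with simply connected complements, the last assertion of the lemma also follows from \cite{AKMRS}.

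\section{Relations among Eichler transformations}\label{sec:alg}

This section is purely algebraic. Let a group $\cG$ act by isometries on a nondegenerate rational quadratic space $W$. Let $\Lambda=U_{123}\oplus N\subset W$ be an even lattice, possibly degenerate and of smaller rank. Put $B=\{e_1,f_1,e_2,f_2,e_3,f_3\}$. For $u\in B$, denote by $\bar u$ the other basis vector of the same plane.

\begin{defn}
An Eichler system on $\Lambda$ is a family of homomorphisms $t_u:\Lambda\cap u^\perp\to\cG$, for $u\in B$, with the following properties. The element $t_u(v)$ acts on $W$ as $E(u,v)$, and $t_u(u)=1$. Moreover, if $u,u'\in B$ lie in different planes, then
\begin{align}
t_u(v)\,t_{u'}(w)\,t_u(-v)&=t_{u'}(E(u,v)w)\qquad\text{for }v\perp u,u'\text{ and }w\perp u',\tag{E1}\label{E1}\\
t_u(u')&=t_{u'}(-u).\tag{E2}\label{E2}
\end{align}
\end{defn}

For a sublattice $M\subset\Lambda$, let $G(M)$ be generated by the $t_u(v)$ with $u\in B\cap M$ and $v\in M\cap u^\perp$. For each $i$, the images of $t_{e_i}$ and $t_{f_i}$ already generate $G(\Lambda)$. Indeed, let $u$ lie in another plane. These images contain $t_u(e_i)$ and $t_u(f_i)$ by \eqref{E2}. Conjugating $t_u(e_i)$ by $t_{f_i}(w)$ gives $t_u(e_i+w-q(w)f_i)$, for any $w$ orthogonal to $U_i$ and $u$.

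Define
\begin{equation}\label{equ:h}
h=\big(t_{e_3}(e_2)\,t_{f_3}(f_2)\,t_{e_3}(e_2)\big)^2,\qquad
h'=\big(t_{e_3}(f_2)\,t_{f_3}(e_2)\,t_{e_3}(f_2)\big)^2 .
\end{equation}
Both act as $-1$ on $U_{23}$ and as the identity on its orthogonal complement.

\begin{prop}\label{prop:kernel}
For any Eichler system, the kernel of $G(\Lambda)\to\Or(W)$ is generated by $h^2$ and $hh'$. Moreover $h^4=1$.
\end{prop}

This is a surjective stability statement of the kind familiar for $K_2$ \cite{Stein,vdK}, except that here the summand $N$ grows and the number of planes is fixed. It follows from the next two lemmas.

\begin{lem}\label{lem:base}
Proposition \ref{prop:kernel} holds for $N=0$. Any element of $G(U_{123})$ that fixes $e_1$ and $f_1$ lies in $G(U_{23})$.
\end{lem}

\begin{proof}
Identify $U_{123}$ with $\bigwedge^2\Z^4$ under the wedge pairing, by
\[
(e_1,f_1,e_2,f_2,e_3,f_3)=(\epsilon_{12},\epsilon_{34},\epsilon_{13},\epsilon_{42},\epsilon_{14},\epsilon_{23}),\qquad\epsilon_{ij}=\epsilon_i\wedge\epsilon_j .
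\]
By \eqref{E2}, there are twelve generators $t_u(u')$ up to inversion, one for each unordered pair $\{u,u'\}$. After inverting some of them, they act as the twelve elementary matrices of $\SL_4(\Z)$. Label them $x_{ij}$ accordingly. If $x_{ij}$ belongs to $\{u,u'\}$, then $x_{ji}$ belongs to $\{\bar u,\bar u'\}$.

Any pair other than $\{\bar u,\bar u'\}$ contains a vector $u''$ orthogonal to both $u$ and $u'$. If $u''\in\{u,u'\}$, the two generators lie in the abelian image of $t_{u''}$. Otherwise \eqref{E1} shows that their commutator is trivial or of the form $x_{kl}^{\pm1}$, and the action on $W$ determines which. Thus the $x_{ij}$ satisfy the Steinberg relations, and $G(U_{123})$ is a quotient of $\mathrm{St}_4(\Z)$.

By \cite[Theorem 10.1]{Milnor}, the kernel of $\mathrm{St}_4(\Z)\to\SL_4(\Z)$ has order two and is generated by $(x_{12}x_{21}^{-1}x_{12})^4$. With our labels $h=(x_{12}x_{21}^{-1}x_{12})^2$ and $h'=(x_{43}^{-1}x_{34}x_{43}^{-1})^2$. So this generator maps to $h^2$, and $hh'$ comes from a lift of $-I$. Only $\pm I$ act trivially on $\bigwedge^2\Z^4$, which proves the first claim.

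The stabilizer of $\epsilon_{12}$ and $\epsilon_{34}$ in $\SL_4(\Z)$ is the block group $\SL_2(\Z)\times\SL_2(\Z)$. It is generated by the matrices of $x_{12},x_{21},x_{34},x_{43}\in G(U_{23})$. Since $h,h'\in G(U_{23})$, the second claim follows.
\end{proof}

If $N\ne0$, write $N=N'\oplus\Z v_0$ as an abelian group, and put $\Lambda'=U_{123}\oplus N'$. Choose $p\in W$ with $p\perp\Lambda'$ and $p\cdot v_0=1$.

\begin{lem}\label{lem:orbit}
The stabilizer of $p$ in $G(\Lambda)$ is $H:=G(\Lambda')$.
\end{lem}

\begin{proof}
Clearly $H$ fixes $p$. The set
\[
\cO=\{x\in p+\Lambda\mid x\cdot x=p\cdot p,\ x\cdot\Lambda=\Z\}
\]
is invariant under $G(\Lambda)$. It suffices to construct an equivariant map $\lambda:\cO\to G(\Lambda)/H$ with $\lambda(p)=H$. Eichler's proof of his criterion provides words that carry $p$ to any given $x\in\cO$. We show that their coset is independent of the choices.

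Three observations will be used. First, $t_u(v)x=x-(x\cdot v)u$ whenever $x\perp u$. Second, let $u,u'$ lie in different planes and let $w,w'$ be orthogonal to both planes. Then \eqref{E1} gives
\begin{equation}\label{equ:comm}
t_{u'}(w')\,t_u(w)=t_u(w)\,t_{u'}(w')\,t_{u'}((w\cdot w')u).
\end{equation}
The third observation is the following.
\begin{itemize}
\item[$(*)$] Let $u'\in B$, and let $g$ be a product of elements $t_u(v)$ with $u$ outside the plane of $u'$ and $v\perp u'$. If $t_{u'}(y)$ fixes $gp$, then it fixes $gH$.
\end{itemize}
Indeed, $g^{-1}t_{u'}(y)g=t_{u'}(y')$ for some $y'$, by \eqref{E1}. This element fixes $p$, so $p\cdot y'=0$ and $y'\in\Lambda'$.

\medskip
\noindent\textbf{Step 1: vectors with a coordinate equal to one.}
Let $u\in B$ lie in the plane $U$, and set $\cO_u=\{x\in\cO\mid x\cdot u=1\}$. This set contains $p+\bar u=t_{\bar u}(-v_0)p$. Each $x\in\cO_u$ equals $t_u(y)(p+\bar u)$ for a unique $y\in\Lambda\cap U^\perp$. Define
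\[
\lambda_u(x)=t_u(y)\,t_{\bar u}(-v_0)H .
\]
The map $\lambda_u$ commutes with every $t_u(v)$.

We claim that it also commutes with $G(\Lambda\cap U^\perp)$. Let $t_{u'}(w)$ be a generator of this group. By \eqref{E1}, it is enough to check the claim at $p+\bar u$. With $c=-p\cdot w$, both $t_{u'}(w)$ and $t_u(cu')=t_{u'}(-cu)$ send $p+\bar u$ to $p+\bar u+cu'$. So $t_{u'}(w+cu)$ fixes $p+\bar u$, and by $(*)$ it fixes $\lambda_u(p+\bar u)$. The claim follows.

Next we show that
\begin{equation}\label{equ:overlap}
\lambda_u=\lambda_{u'}\quad\text{on }\cO_u\cap\cO_{u'},
\end{equation}
when $u'$ lies in a plane $U'\ne U$. Both maps commute with $t_u(u')=t_{u'}(-u)$, and with $t_u(w)$ for $w\perp U\oplus U'$. These elements move any point of $\cO_u\cap\cO_{u'}$ to $p+\bar u+\bar u'$. At that point the two values are
\[
t_{\bar u'}(-v_0)\,t_{\bar u}(-v_0)H\qquad\text{and}\qquad t_{\bar u}(-v_0)\,t_{\bar u'}(-v_0)H .
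\]
They agree by \eqref{equ:comm}, since $t_{\bar u'}(\bar u)\in H$.

\medskip
\noindent\textbf{Step 2: vectors orthogonal to $U_{12}$.}
Suppose that $x\in\cO$ is orthogonal to the plane $U$ of $u$. There is $w\in\Lambda\cap U^\perp$ with $x\cdot w=-1$, and then $t_u(w)x=x+u\in\cO_{\bar u}$. Put
\[
\mu_u(x,w)=t_u(-w)\,\lambda_{\bar u}(x+u)=t_u(-w)\,t_{\bar u}(x-p)\,t_u(-v_0)H .
\]

Now assume $x\perp U_{12}$. Let $u,u'\in B\cap U_{12}$ lie in different planes, and choose $w,w'\perp U_{12}$ with $x\cdot w=x\cdot w'=-1$. By $(*)$, the coset $\mu_u(x,w)$ is fixed by $t_{u'}(y)$ whenever $y\perp u',x$. Step 1 gives
\[
t_{u'}(w')t_u(w)\,\mu_u(x,w)=\lambda_{\bar u}(x+u+u')=\lambda_{\bar u'}(x+u+u')=t_u(w)t_{u'}(w')\,\mu_{u'}(x,w').
\]
Since $t_{u'}(u)$ fixes $\mu_u(x,w)$, equation \eqref{equ:comm} yields $\mu_u(x,w)=\mu_{u'}(x,w')$. So all these cosets have a common value $\lambda(x)$, and
\begin{equation}\label{equ:fixed}
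t_u(y)\lambda(x)=\lambda(x)\qquad\text{for }u\in B\cap U_{12}\text{ and }y\perp u,x .
\end{equation}
Taking $y\in U_2$ shows that $\mu_{e_1}(x,w)=\lambda(x)$ also when $w$ has a component in $U_2$. Taking $x=p$ and $w=-v_0$ shows that $\lambda(p)=H$.

\medskip
\noindent\textbf{Step 3: vectors orthogonal to $U_1$.}
For $x\perp U_1$ and $g\in G(\Lambda\cap U_1^\perp)$, Step 1 and \eqref{E1} give $\mu_{e_1}(gx,gw)=g\mu_{e_1}(x,w)$. By Proposition \ref{prop:eichler}(1), some $g\in G(U_{23})$ makes $gx$ orthogonal to $U_{12}$. Hence $\lambda(x):=\mu_{e_1}(x,w)$ is independent of $w$. This defines $\lambda$ on $\cO\cap U_1^\perp$, and it commutes with $G(\Lambda\cap U_1^\perp)$.

We claim that $\lambda(gx)=g\lambda(x)$ whenever $g\in G(U_{123})$ and both $x$ and $gx$ are orthogonal to $U_1$. We may assume $x\perp U_{12}$. Let $M=U_{123}\cap x^\perp$, and let $J$ be generated by the $t_u(y)$ with $u\in B\cap U_{12}$ and $y\in M\cap u^\perp$. This group preserves $M$ and fixes $x$. By \eqref{equ:fixed} it also fixes $\lambda(x)$.

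The pair $(\xi,\eta)=(g^{-1}e_1,g^{-1}f_1)$ lies in $M$, and $J$ moves it to $(e_1,f_1)$ as follows. First use $G(U_{12})\subset J$ to arrange $\xi\perp U_1$. Let $w$ be the projection of $-\eta$ to $U_1^\perp$. Then $t_{f_1}(-\xi)t_{e_1}(w)$ sends $\xi$ to $e_1$. The second vector now has the form $t_{e_1}(y)f_1$ with $y\in M\cap U_1^\perp$, and we finish with $t_{e_1}(-y)$.

So there is $j\in J$ such that $gj$ fixes $e_1$ and $f_1$. By Lemma \ref{lem:base}, $gj\in G(U_{23})$. Therefore $\lambda(gx)=\lambda(gjx)=gj\lambda(x)=g\lambda(x)$.

\medskip
\noindent\textbf{Step 4: all vectors.}
Every $x\in\cO$ is moved into $U_1^\perp$ by some $g\in G(U_{12})$. By Step 3, $\lambda$ thus extends uniquely to a $G(U_{123})$-equivariant map on $\cO$. Let $t=t_u(n)$ with $u\in\{e_3,f_3\}$ and $n\in N$. Then $t$ commutes with $g$ by \eqref{E1}, and $t\in G(\Lambda\cap U_1^\perp)$. Hence
\[
\lambda(tx)=g^{-1}\lambda(tgx)=g^{-1}t\,\lambda(gx)=t\lambda(x).
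\]
These elements $t$ and $G(U_{123})$ generate $G(\Lambda)$, so $\lambda$ is equivariant.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:kernel}]
An element acting trivially on $W$ fixes $p$, so it lies in $G(\Lambda')$ by Lemma \ref{lem:orbit}. Induction on the rank of $N$ reduces the statement to Lemma \ref{lem:base}.
\end{proof}

\section{Eichler systems of diffeomorphisms}\label{sec:crit}

In $X_1$, only one hyperbolic plane is known to be represented by spheres. Here we explain how to obtain the other maps $t_u$ as commutators. We will need this for $\Mod(X_1)$ and for a double cover, so we list exactly what is used.

Let $\cG$ act on $W=L_{X_1}\otimes\Q$ by isometries. Suppose given the following:
\begin{itemize}
\item an involution $\sigma\in\cG$ acting as $s_{e-f}$;
\item a homomorphism $t_e:L_X^{\ev}\to\cG$ lifting $E(e,\cdot)$, and $t_f=\sigma t_e\sigma$;
\item a subgroup $G_0\subset\cG$ whose elements fix $e$ and $f$, preserve $L_X$, and satisfy \eqref{equ:equiv}.
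\end{itemize}
Let $V=U_{23}\oplus N$ be a sublattice of $L_X^{\ev}$. Put $(e_1,f_1)=(e,f)$ and $\Lambda=U_1\oplus V$, and extend $t_e,t_f$ by $t_e(e)=t_f(f)=1$. For $u\in\{e_2,f_2,e_3,f_3\}$, set $a_u=t_e(-u)$ and $b_u=t_f(-u)$. These act as $E(u,e)$ and $E(u,f)$. For $w\in V\cap u^\perp$, define $\theta_u(w)\in\cG$ by
\begin{equation}\label{equ:theta}
t_f(w)\,a_u\,t_f(-w)=a_u\,\theta_u(w)\,b_u^{-q(w)}.
\end{equation}
As $E(f,w)e=e+w-q(w)f$, the element $\theta_u(w)$ acts as $E(u,w)$. If $g\in G_0$ preserves $V$ and fixes $u$, then \eqref{equ:equiv} shows that $g$ commutes with $a_u$ and $b_u$, and that
\begin{equation}\label{equ:thetaequiv}
g\,\theta_u(w)g^{-1}=\theta_u(gw).
\end{equation}

\begin{prop}\label{prop:crit}
Suppose that for each $u$, the elements $a_u$ and $b_u$ commute, and $\theta_u(w)\in G_0$ for all $w$ in a generating set of $V\cap u^\perp$. Then $t_e$, $t_f$ and
\[
t_u(w+ie+jf):=\theta_u(w)\,a_u^i\,b_u^j
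\]
form an Eichler system on $\Lambda$. Moreover $G(V)\subset G_0$.
\end{prop}

\begin{proof}
Fix $u$ and drop it from the notation. Suppose $\theta(w)\in G_0$. Then $\theta(w)$ commutes with $a$ and $b$. By \eqref{equ:equiv}, it conjugates $t_f(w')$ to $t_f(w')b^{w\cdot w'}$, for any $w'\in V\cap u^\perp$. Equivalently,
\begin{equation}\label{equ:ftheta}
t_f(w')\,\theta(w)\,t_f(-w')=\theta(w)\,b^{-w\cdot w'}.
\end{equation}
Conjugating \eqref{equ:theta} by $t_f(w')$ now gives $\theta(w'+w)=\theta(w')\theta(w)$. So the vectors $w$ with $\theta(w)\in G_0$ form a subgroup, which by hypothesis is all of $V\cap u^\perp$. Thus $\theta$ and $t_u$ are homomorphisms, and $G(V)\subset G_0$. Since $t_f(u)=b^{-1}$ commutes with $a$, we have $t_u(u)=\theta(u)=1$.

We verify \eqref{E1}. Equations \eqref{equ:theta} and \eqref{equ:ftheta} give the required formula when $t_f(w)$ conjugates $t_u$. The element $\sigma$ exchanges $a$ and $b$ and commutes with $\theta$, so the formula also holds when $t_e(w)$ conjugates $t_u$. The case where $t_u(v)$ conjugates $t_e$ or $t_f$ follows from \eqref{equ:equiv}. It remains to conjugate $t_{u'}$ by $t_u(w+ie+jf)$, with $u,u'\in V$. The factor $\theta_u(w)$ is handled by \eqref{equ:thetaequiv}. The other two factors are $t_e(-iu)$ and $t_f(-ju)$, which we have already treated.

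Relation \eqref{E2} holds by definition if one of the vectors is $e$ or $f$. For $u,u'\in V$, equation \eqref{equ:theta} says
\[
\theta_u(u')=a_u^{-1}b_{u'}^{-1}a_ub_{u'},\qquad\theta_{u'}(u)=a_{u'}^{-1}b_u^{-1}a_{u'}b_u .
\]
The second element lies in $G_0$, so it equals its conjugate by $\sigma$. That conjugate is $b_{u'}^{-1}a_u^{-1}b_{u'}a_u=\theta_u(u')^{-1}$.
\end{proof}

\section{Two stabilizations}\label{sec:two}

Assume that $L_X$ contains a hyperbolic plane $U_3$. Let $U_2$ be the homology of the summand in $X_1$, and $U_1=\langle e,f\rangle$ that of the further summand in $X_2$. We apply Sections \ref{sec:wall} and \ref{sec:crit} with $X_1$ in place of $X$, and with
\[
\cG=\Mod(X_2),\qquad G_0=\st(\Mod(X_1)),\qquad V=L_{X_1}^{\ev},\qquad\Lambda=L_{X_2}^{\ev}.
\]
Let $G$ be generated by $t_e(V)$ and $t_f(V)$. It is normalized by $G_0$ and by $\sigma$. In the summand carrying $U_2$, let $S'$ be a factor sphere in class $e_2$. Let $r_\pm\in G_0$ be the twists along the diagonal and the antidiagonal, in the classes $e_2\pm f_2$.

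\begin{prop}\label{prop:iso}
The action on homology is an isomorphism $G\to E(\Lambda)$. Moreover $t_{S'}(w)\in G$ for all $w\in L_X^{\ev}$.
\end{prop}

\begin{proof}
We check the hypothesis of Proposition \ref{prop:crit}, first for $u=e_2$. By Proposition \ref{prop:wall}(3), $a_u=t_{S'}(e)$. Conjugating by $\sigma$ gives $b_u=t_{S'}(f)$. So $a_u$ and $b_u$ commute, and $\theta_u(u)=1$.

Let $w\in L_X^{\ev}$. By Proposition \ref{prop:wall}(2), $t_f(w)$ has a representative that is the identity near $S'$. Hence
\[
t_f(w)\,a_u\,t_f(-w)=t_{S'}(e+w-q(w)f),
\]
so that $\theta_u(w)=t_{S'}(w)$. This element lies in $G$ by \eqref{equ:theta}, and in $G_0$ by Proposition \ref{prop:wall}(2). Since $V\cap u^\perp=\Z u\oplus L_X^{\ev}$, the hypothesis holds for $e_2$. By Propositions \ref{prop:eichler}(2) and \ref{prop:wall}, elements of $\Mod(X_1)$ carry $e_2$ to each of $f_2,e_3,f_3$. Conjugating by their stabilizations gives the hypothesis for these vectors as well.

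We obtain an Eichler system with $G(\Lambda)=G$. By Proposition \ref{prop:kernel}, it remains to show that $h^2=hh'=1$.

The element $h$ lies in $G_0$ and sends $e_2\pm f_2$ to their negatives. By the last assertion of Lemma \ref{lem:word}, it commutes with $r_+$ and $r_-$. On the other hand, we can conjugate the formula \eqref{equ:h} using \eqref{equ:thetaequiv}. The twist $r_-$ fixes $U_3$ and exchanges $e_2$ and $f_2$, so it conjugates $h$ to $h'$. The product $r_+r_-$ fixes $U_3$ and is $-1$ on $U_2$, so it conjugates $h$ to $h^{-1}$. Thus $h=h'=h^{-1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:split}]
Let $\chi_+$ and $\chi_-$ be the characters of $\Or(L_{X_2})$ given by the orientations of the maximal positive and negative subspaces.

Suppose first that $L_X$ is even. By Proposition \ref{prop:eichler}(3), $E(\Lambda)$ is the common kernel of $\chi_+$ and $\chi_-$. The commuting involutions $\sigma$ and $r_+$ generate a group $F$ that maps isomorphically onto $\Or(L_{X_2})/E(\Lambda)$.

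Suppose next that $L_X$ is odd. Then $\Lambda^*/\Lambda$ has order four, and $\Or(L_{X_2})$ preserves its subgroup $L_{X_2}/\Lambda$ of order two. So the action on $\Lambda^*/\Lambda$ defines a third character $\chi$, and $E(\Lambda)$ is the common kernel of $\chi_+,\chi_-,\chi$. The reflection in a class $\alpha$ of square $\pm1$ has $\chi=-1$, because it changes half of a characteristic vector by an odd multiple of $\alpha$.

In this case $X_1\cong X\#\CP^2\#\bCP^2$ \cite{Wall}. Complex conjugation on each of the last two summands gives elements $\rho_+,\rho_-\in G_0$ with disjoint supports. Their squares are powers of the neck twists, hence trivial. On $\sigma,\rho_+,\rho_-$ the triple $(\chi_+,\chi_-,\chi)$ takes the values
\[
(1,-1,1),\qquad(-1,1,-1),\qquad(1,-1,-1).
\]
So these commuting involutions again generate a group $F$ that maps isomorphically onto $\Or(L_{X_2})/E(\Lambda)$.

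In both cases $F$ normalizes $G$. By Proposition \ref{prop:iso}, the group $GF$ maps isomorphically onto $\Or(L_{X_2})$. Let $s$ be the inverse.

A non-characteristic class $\alpha$ of square $-2$ satisfies $\alpha\cdot\Lambda=\Z$. By Proposition \ref{prop:eichler}(2), $\alpha=g(e-f)$ for some $g\in G$. Then $s(s_\alpha)=g\sigma g^{-1}$ is the twist along the image of the antidiagonal under $g$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:two}]
Suppose that $L_X$ contains a hyperbolic plane. Let $A\subset X$ be a sphere of square $\pm2$. Apply Lemma \ref{lem:word} in $X_1$ and stabilize once more. This expresses $\st^2(\tau_A)$ as a word in $r_\pm$ and $t_{S'}([A])$. By Proposition \ref{prop:iso}, $\st^2(\varphi)$ therefore lies in $G\langle r_+,r_-\rangle$. This group acts faithfully on homology, since $G$ does and $\chi_\pm$ separate the four cosets. So $\st^2(\varphi)=1$.

Otherwise $L_X$ is definite or is $\langle1\rangle\oplus\langle-1\rangle$. The latter has no class of square $\pm2$. In the definite case, the classes of spheres of square $\pm2$ form a finite root system. By Lemma \ref{lem:word} and \eqref{equ:twist}, the stabilized twists $r_\alpha$ depend only on the classes, and they satisfy $r_\alpha^2=1$ and $r_\beta r_\alpha r_\beta=r_{s_\beta\alpha}$. These relations present the Weyl group \cite[Theorem 2.4.3]{Carter}, which acts faithfully on $L_X$. So in this case already $\st(\varphi)=1$.
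\end{proof}

\begin{rmk}\label{rmk:sharp}
One stabilization does not suffice in Theorem \ref{thm:two}. A Lefschetz pencil of quartic surfaces writes the identity of $K3$ as a product of Dehn--Seidel twists. Along the section given by a base point, the vertical tangent bundle has degree $-1$. So on $K3$ minus a ball, the same product is the boundary twist. The neck twist of $K3\#K3$ is thus a product of Dehn--Seidel twists, and Lin \cite{Lin} proved that it survives one stabilization.
\end{rmk}

\section{One stabilization and smooth fillings}\label{sec:fill}

When $X$ contains many $(-2)$-spheres, they can take over the role of the first stabilization, at the cost of one element of order at most two.

\begin{defn}
A sublattice $V\subset L_X^{\ev}$ is spherical if
\begin{itemize}
\item $V=U_{23}\oplus N$, where $N$ contains two vectors with product $1$;
\item every $\alpha\in V$ with $\alpha\cdot\alpha=-2$ and $\alpha\cdot V=\Z$ is represented by an embedded sphere.
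\end{itemize}
\end{defn}

\begin{prop}\label{prop:one}
Let $V\subset L_X^{\ev}$ be spherical. There is $z\in\Mod(X_1)$ with $z^2=1$ and the following property. Let $\varphi$ be a product of twists along $(-2)$-spheres with classes in $V$. If $\varphi$ acts trivially on $L_X$ and has spin number $\Delta\in\Z/2$, then
\[
\st(\varphi)=z^{\Delta}.
\]
\end{prop}

\begin{proof}
To keep track of the spin number, we work in the group $\cG$ of pairs $(g,\tilde g)\in\Mod(X_1)\times\widetilde\Or$ in which $\tilde g$ lifts the action of $g$. Lift the twist along a $(-2)$-sphere in class $\alpha$ by $\tilde s_\alpha$. Lift $t_e(v)$ by following the path $E(e,cv)$, $0\le c\le1$, from the identity. We keep the same names for the lifts. Let $G_0$ be generated by the lifted twists along $(-2)$-spheres in $X$.

The lifts are compatible with conjugation, so \eqref{equ:twist} and \eqref{equ:equiv} hold in $\cG$. The relation $\tau_{A'}r=t_e(\alpha)$ from the proof of Lemma \ref{lem:word} also lifts, because $\tilde s_{\alpha+ce}\tilde s_\alpha$ is a path from the identity covering $E(e,c\alpha)$. Hence \eqref{equ:word} holds in $\cG$, and the lifted twist $r_\alpha\in G_0$ depends only on $\pm\alpha$.

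We check the hypothesis of Proposition \ref{prop:crit} for $u\in U_2$; the case $u\in U_3$ is symmetric. For $y\in\Z u\oplus N$, put
\[
\alpha(y)=y+e_3-(1+q(y))f_3 .
\]
This class has square $-2$ and pairs to $1$ with $f_3$, so it is represented by a sphere. We have
\[
\alpha(y+y')-\alpha(y)-\alpha(y')+\alpha(0)=-(y\cdot y')f_3 .
\]
So the span of these classes contains $f_3$, and hence equals $V\cap u^\perp$.

Fix $\alpha=\alpha(y)$, and note that $\alpha\pm u=\alpha(y\pm u)$. Write $a=a_u$, $b=b_u$, $P=t_e(-\alpha)$ and $Q=t_f(\alpha)$. By \eqref{equ:word}, $\sigma r_\alpha=QPQ$, and this element conjugates $b$ to $a$. For $k=\pm1$, formula \eqref{equ:word} for $\alpha+ku$ gives
\[
\sigma r_{\alpha+ku}=b^{-k}Qa^kPQb^{-k}=b^{-k}(Qa^kQ^{-1})a^{-k}\,\sigma r_\alpha .
\]
The element $g_k=r_{\alpha+ku}r_\alpha\in G_0$ fixes $u$, so it commutes with $a$ and $b$. Therefore
\[
Qa^kQ^{-1}=g_kb^ka^k .
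\]
Since $s_\alpha(\alpha-u)=-(\alpha+u)$, we have $g_1g_{-1}=1$. Multiplying the equations for $k=1$ and $k=-1$ gives $bab^{-1}a^{-1}=1$. The equation for $k=1$ then says that $\theta_u(\alpha)=g_1\in G_0$.

We thus have an Eichler system on $\Lambda=U_1\oplus V$. As in Proposition \ref{prop:iso}, the twist $r_{e_2-f_2}$ commutes with $h$ and conjugates it to $h'$. So $h=h'$. By Proposition \ref{prop:kernel}, the kernel of the action of $G(\Lambda)$ is $\{1,h^2\}$.

The $\widetilde\Or$-component of $h^2$ is the nontrivial deck transformation. Indeed, the paths used to lift $t_{e_3}(e_2)$ and $t_{f_3}(f_2)$ may be taken to be the one-parameter groups of Eichler transformations, by \eqref{equ:theta} and continuity. They lie in a copy of $\SL_2(\R)$ acting on $U_{23}\otimes\R\cong M_2(\R)$ by left multiplication. The word $(x_{12}x_{21}^{-1}x_{12})^4$ represents the generator $\SO(2)$ of $\pi_1\SL_2(\R)$. This circle rotates a positive plane in $U_{23}\otimes\R$ once, which is the nontrivial loop in $\mathcal E$.

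By \eqref{equ:word}, each twist in $\varphi$ lifts to $\sigma G(\Lambda)$, and $\sigma$ normalizes $G(\Lambda)$. The number of twists is even, since their product has determinant one. So the lifted product lies in $\{1,h^2\}$, and it equals $h^2$ exactly when $\Delta=1$. Take $z$ to be the image of $h^2$ in $\Mod(X_1)$.
\end{proof}

\textbf{It remains to find a condition that forces $z=1$.} Let $M_n$ be the Milnor fiber of $z_0^2+z_1^3+z_2^n$. It is a Lefschetz fibration over a disc $D_n$ whose fiber $F$ is a one-holed torus. The vanishing cycles are $n$ consecutive pairs $c_1,c_2$, where $c_1$ and $c_2$ meet once; see \cite[Chapters 7 and 8]{GS}. For $k<n$, we regard $M_k$ as the part of $M_n$ over a subdisc $D_k$ containing the first $k$ pairs of critical values. The next lemma is modeled on the arguments of Mandelbaum \cite{Mandelbaum} and Gompf \cite{Gompf} for dissolving fiber sums.

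\begin{lem}\label{lem:dissolve}
If $M_{15}$ embeds in the interior of $X$, then $X_1$ contains two disjoint punctured copies of $S^2\times S^2$ that miss $M_7$.
\end{lem}

\begin{proof}
Take a collar $\partial F\times[0,1]\times D_{13}\cong S^1\times D^3$ just outside the horizontal boundary of $M_{13}$. Replace it by $D^2\times\partial([0,1]\times D_{13})$, and call the result $Z$. This surgery caps off the fibers of $M_{13}$, giving a torus fibration $\widehat M\to D_{13}$ inside $Z$. The sphere $\{0\}\times\partial([0,1]\times D_{13})$ has square zero and meets $\widehat M$ in a section.

The surgery can be shrunk into a neighborhood $\Omega$ of the part of $M_{13}$ carrying the pairs $8,\dots,13$. This neighborhood misses $M_7$, is simply connected, and has even intersection form. So the surgery changes $\Omega$ by a connected sum with an $S^2$-bundle over $S^2$. The capped fiber and the sphere above span a hyperbolic plane, so the form stays even and the bundle is trivial. Thus $Z\cong X_1$ by a diffeomorphism that is the identity on $M_7$.

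The vanishing cycles $c_1$ of the pairs $14$ and $15$ give a $(-2)$-sphere outside $\widehat M$. Tube it to the sphere of square zero, outside $\widehat M$. We get a $(-2)$-sphere that meets $\widehat M$ in the same section. Write it as the union of the section over $D_{12}$ and a disc $D$.

Over $\gamma=\partial D_{12}$, the fibration $\widehat M$ is a product $T^2\times\gamma$ in which the section is constant. Gluing $T^2\times D^2$ to $\widehat M|_{D_{12}}$ by this product structure gives the elliptic surface $E(2)$, whose section has square $-2$. So the section over $D_{12}$ has normal Euler number $-2$ relative to the product framing, and $D$ has relative Euler number $0$. Hence $D$ has a tubular neighborhood $\delta\times D$ that meets $T^2\times\gamma$ in $\delta\times\gamma$, compatibly with the products. Here $\delta\subset T^2$ is a small disc disjoint from $F$.

Choose disjoint properly embedded arcs $d_1,d_2$ in $T^2\setminus\operatorname{int}\delta$ such that $d_i$ meets $c_i$ once and misses the other curve. Then
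\[
S_i=(d_i\times\gamma)\cup(\partial d_i\times D),\qquad i=1,2,
\]
are disjoint embedded spheres. They have square zero, since parallel arcs give disjoint copies.

Let $A_i\subset M_{13}$ be the $(-2)$-sphere formed by the thimbles of $c_i$ in the pairs $12$ and $13$. We take the vanishing paths to start at a base point on $\gamma$. Then $A_i$ meets $T^2\times\gamma$ in one copy of $c_i$, and it misses $\delta\times D$ and $M_7$. So $A_i$ meets $S_i$ transversally once and misses the other sphere $S_j$. Make $A_1$ transverse to $A_2$, and remove their intersection points by tubing $A_1$ into parallel copies of $S_2$ \cite{Norman}. This does not change the square of $A_1$. Regular neighborhoods of $S_1\cup A_1$ and $S_2\cup A_2$ are now disjoint plumbings with weights $(0,-2)$. Each is a punctured $S^2\times S^2$.
\end{proof}

\begin{prop}\label{prop:ztrivial}
In Proposition \ref{prop:one}, suppose that $M_{15}$ embeds in $X$ with $H_2(M_7)\subset V$. Then $z=1$.
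\end{prop}

\begin{proof}
Let $\varphi$ be the $42$nd power of the monodromy of $M_7$. It is a homologically trivial product of twists along spheres in $M_7$, and its spin number is odd \cite{KLMM,YZ}. Hence $z=\st(\varphi)$. By Lemma \ref{lem:dissolve}, $X_1=X'\#2(S^2\times S^2)$ with $M_7\subset X'$. Theorem \ref{thm:two} applied to $X'$ gives $z=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fill}]
Let $X$ be the fiber and $\psi\in\Mod(X)$ the monodromy. The topological filling implies that $\psi$ acts trivially on $L_X$. The $k$-fold stabilization has a smooth filling exactly when $\st^k(\psi)=1$; see \cite[Section 6]{YZ}.

In the vector space of systems of equations of the given multidegree, a general point of the discriminant hypersurface defines a surface with one node. The fundamental group of the complement is generated by meridians. So $\psi$ is a product of twists along vanishing spheres, and Theorem \ref{thm:two} gives $\st^2(\psi)=1$.

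Let $V\subset L_X$ be the orthogonal complement of the hyperplane class, which is the lattice generated by the vanishing cycles. Since $p_g>0$, the results of Beauville \cite{Beauville} and Ebeling \cite[Chapter 5]{Ebeling} show that it is a complete vanishing lattice. In particular, $V$ contains the orthogonal sum of two hyperbolic planes and $A_2(-1)$, and the vanishing cycles are all the $\alpha\in V$ with $\alpha\cdot\alpha=-2$ and $\alpha\cdot V=\Z$. So $V$ is spherical, and the first case follows from Proposition \ref{prop:one}. A base change of order two repeats the product of twists, and so doubles the spin number.

Finally, suppose that one equation has degree $d\ge15$. Choose the other equations so that they define a smooth threefold. Take affine coordinate functions $z_0,z_1,z_2$ that restrict to local coordinates on it at a point. Homogenizing $z_0^2+z_1^3+z_2^{15}$ to degree $d$ gives a surface with this singularity. A nearby smooth complete intersection contains $M_{15}$ in the complement of a hyperplane. It is diffeomorphic to $X$ by a map preserving the hyperplane class. Proposition \ref{prop:ztrivial} now gives $z=1$, and hence $\st(\psi)=1$.
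\end{proof}

\end{document}
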